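\documentclass[11pt,a4paper]{article}
\title{Equations of Nearly Linear Degree for Projective Toric Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\codim}{codim}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmpl}[defn]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{prps}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lemma}[defn]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a projective toric variety of degree $V\ge 2$, not necessarily normal. A long-standing conjecture, the weak form of the Eisenbud--Goto conjecture for toric varieties, says that the ideal of $X$ is generated in degree at most $V$.

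It is shown that the ideal is generated in degree at most $100\,V(\log_2V)^2$, whatever the dimension, the codimension and the ground field. The general bound of Sturmfels is $V\cdot\codim X$, which can be quadratic in $V$. The proof applies Hall's marriage theorem to the simplices of a regular triangulation, and controls the failure of Hall's condition with the Alexandrov--Fenchel inequality.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

Let $A=\{a_1,\dots,a_n\}$ be a set of vectors which generate the lattice $\ZZ^{d+1}$ and lie on an affine hyperplane not passing through the origin. Over a field $K$, the toric ideal $I_A\subset K[x_1,\dots,x_n]$ is spanned by the binomials $x^p-x^q$ with $\sum p_ia_i=\sum q_ia_i$. It defines a projective variety $X_A$ of dimension $d$, whose degree $V$ is the normalised volume of the polytope $\conv A$ (\cite{Stu97}, Theorem 1.4).

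Eisenbud and Goto \cite{EG84} conjectured that a non-degenerate projective variety has regularity at most its degree minus its codimension plus one. Its ideal would then be generated by forms of degree at most the degree of the variety. Sturmfels (\cite{Stu97}, Conjectures 4.1 and 4.2) drew attention to the toric case of both statements. McCullough and Peeva \cite{MP18} have since shown that for arbitrary varieties no polynomial in the degree bounds the degrees of the generators. The toric case is still open.

The conjectured bound holds for curves \cite{GLP83} and for toric varieties of codimension two \cite{PS98}. It also holds for several classes of simplicial toric varieties \cite{HH03}, \cite{Nit12}, \cite{GGG26}. For an arbitrary $A$, the best published bound known to us is that of Sturmfels (\cite{Stu97}, Lemma 4.6): $I_A$ is generated in degree at most $V\cdot\codim X_A$. The codimension can be as large as $V-1$, so in terms of the degree alone this is quadratic. For the regularity, Caviglia and Hilmer \cite{CH26} have recently given bounds in terms of $V$ alone, which are exponential.

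Sturmfels obtains his bound by splitting a relation into circuits, and each circuit may contribute $V$. In this paper we work with one monomial of a minimal generator and ask which relations could be applied to it.

Fix a regular triangulation of $A$. The parallelepipeds spanned by its simplices contain exactly $V$ points of a generic translate of the lattice. Take one of these points, add to it a vector $a_i$ which is not a vertex of its simplex, and reduce the result back to one of the $V$ points. Suppose that we can give each point its own factor $x_i$ of a monomial $x^z$. Then we have a map of a finite set to itself, and a cycle of this map is a relation which applies to $x^z$. By Hall's theorem, the factors can be handed out in this way unless there is a face $\sigma$ with
\begin{align*}
\sum_{i\notin\sigma}z_i\;<\;\text{the volume of the star of }\sigma .
\end{align*}
We call such a face \emph{deficient} (Section \ref{sec-reduction}).

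A deficient face imposes bounds on the exponents of $x^z$, and we are free to choose the triangulation. In Section \ref{sec-stars} we take the one obtained by lifting a set $T$ of the points to height $1$, and get two estimates. The first is good when $T$ has small rank in the Gale dual of $A$. The second comes from the Alexandrov--Fenchel inequality and is good when that rank is proportional to the size of $T$. In Section \ref{sec-counting} we bound the total volume of all the simplices on $A$. This is what allows us, in Section \ref{sec-generators}, to split the variables into a set of rank at most $\log_2V$ and a set to which the second estimate applies.

The outcome is the following (Theorem \ref{thm-main}).

\begin{theorem*}[Degree Bound]
Let $X_A$ be a projective toric variety of dimension $d$ and degree $V\ge2$ over any field, and put $\lambda=\log_2V$. Then $I_A$ is generated by binomials of degree at most
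\begin{align*}
V\lambda\cdot\min\bigl\{\,100\,\lambda,\;\;33+16\ln(d+1+2\lambda)\,\bigr\}.
\end{align*}
\end{theorem*}

A toric hypersurface of degree $V$ needs an equation of degree $V$. So the largest degree of a minimal generator, taken over all toric varieties of degree $V$, is $V^{1+o(1)}$. We do not prove the conjectured bound $V$ itself, nor a bound linear in $V$. The theorem concerns generators only, and makes no claim about regularity or Gr\"obner bases.

\section{Reductions Along a Triangulation}\label{sec-reduction}

\subsection{Configurations and Relations}

We shall need to delete and to project points, so we allow slightly more general objects than in the introduction.

\begin{defn}
A \emph{configuration} is a finite family $A=(a_i)_{i\in I}$ of vectors in a lattice $\Lambda$ of rank $d+1$, which spans $\Lambda_\RR$ and on which some linear form $\deg$ is identically $1$. Repetitions are allowed, and $A$ need not generate $\Lambda$. Its \emph{codimension} is $|I|-d-1$.
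\end{defn}

A \emph{basis} is a subset $\tau\subseteq I$ which indexes a basis of $\Lambda_\RR$. We identify it with the simplex on its points and write $\vol\tau$ for the absolute value of its determinant. The sum of $\vol\tau$ over any triangulation of $\conv A$ is the normalised volume $\vol A$.

For $z\in\RR^I$ and $T\subseteq I$ we write $Az=\sum z_ia_i$ and $z(T)=\sum_{i\in T}z_i$. We denote by $z^+$ and $z^-$ the positive and negative parts of $z$, and by $\one_T$ the indicator vector of $T$. A \emph{relation} is a vector $u\in\RR^I$ with $Au=0$. Its \emph{degree} is $u^+(I)=u^-(I)$.

\begin{defn}
The \emph{Gale rank} $\rho(T)$ of $T\subseteq I$ is the dimension of the projection of the space of relations to $\RR^T$. Equivalently,
\begin{align}\label{eqn-gale-rank}
\rho(T)=|T|-(d+1)+\rk\,(a_i)_{i\notin T}.
\end{align}
\end{defn}

This is the rank function of the matroid dual to that of $A$. By \eqref{eqn-gale-rank}, every basis $\tau$ satisfies
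\begin{align}\label{eqn-basis-count}
|T|-\rho(T)\le|\tau\cap T|\le|T|.
\end{align}

Let $T\subseteq I$ be non-empty and linearly independent, and let $W$ be the real span of the differences $a_j-a_{j'}$ for $j,j'\in T$. All the points of $T$ have the same image $o$ in the lattice $\Lambda/(\Lambda\cap W)$. We write $A/T$ for the configuration made of $o$ and the images of the $a_i$ with $i\notin T$. The bases $\tau\supseteq T$ of $A$ correspond to the bases $\bar\tau=\{o\}\cup(\tau\setminus T)$ of $A/T$ which contain $o$, and
\begin{align}\label{eqn-contract}
\vol\tau=m_T\vol\bar\tau ,
\end{align}
where $m_T$ is the index in $\Lambda\cap W$ of the lattice generated by the differences.

\begin{lemma}\label{lemma-monotone}
\begin{enumerate}
\item Any non-empty subfamily $B$ of $A$, considered in the lattice which it generates, has $\vol B\le\vol A$.
\item $m_T\vol(A/T)\le\vol A$.
\end{enumerate}
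\end{lemma}

\begin{proof}
For the first part, choose $E\subseteq I$ which gives a basis of $\Lambda_\RR$ modulo the span of $B$. As $\tau$ runs through a triangulation of $B$, the simplices $\tau\cup E$ have disjoint interiors, and each has volume at least that of $\tau$ in $B$.

For the second, triangulate $A/T$ by coning from $o$. The corresponding simplices of $A$ have disjoint interiors because their images do. Now apply \eqref{eqn-contract}.
\end{proof}

We recall how regular triangulations are constructed (see \cite{DRS10}). Let $\omega\in\RR^I$ be a vector of heights. For a basis $\tau$, let $\ell_\tau$ be the linear form with $\ell_\tau(a_j)=\omega_j$ for $j\in\tau$, and set
\begin{align*}
c_\tau(i)=\omega_i-\ell_\tau(a_i).
\end{align*}
We call $\omega$ \emph{generic} if $c_\tau(i)\ne0$ whenever $i\notin\tau$. In that case the bases with $c_\tau\ge0$ are the maximal simplices of a triangulation $\Sigma_\omega$. The notation $\tau\in\Sigma$ will always refer to a maximal simplex.

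Now let $\omega$ be arbitrary and $\eta$ generic. For all small $\epsilon>0$ the vector $\omega+\epsilon\eta$ is generic and gives the same triangulation $\Sigma$. We say that $\Sigma$ is \emph{adapted} to $\omega$. The numbers $c_\tau(i)$, computed for $\omega$ itself, are then non-negative for all $\tau\in\Sigma$.

\subsection{Deficient Faces}

\begin{defn}
Let $\Sigma$ be a triangulation of $A$. For $\sigma\subseteq I$ put
\begin{align*}
\st(\sigma)=\sum_{\tau\in\Sigma,\;\tau\supseteq\sigma}\vol\tau .
\end{align*}
We say that $\sigma$ is a \emph{deficient face} of $\Sigma$ for $z\in\NN^I$ if $z(I\setminus\sigma)<\st(\sigma)$.
\end{defn}

Such a $\sigma$ has $\st(\sigma)>0$, so it is indeed a face of $\Sigma$. It may be empty.

\begin{prps}[Reduction]\label{prps-reduction}
Let $\omega$ be generic and let $z\in\NN^I$. If $\Sigma_\omega$ has no deficient face for $z$, then there is an integral relation $w$ of degree at most $\vol A$ such that
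\begin{align*}
w^+\le z\quad\text{and}\quad\omega\cdot w>0 .
\end{align*}
\end{prps}

\begin{proof}
Let $C$ be the cone spanned by $A$. Choose $\xi\in\Lambda_\RR$ so that no point of $\xi+\Lambda$ lies on a hyperplane spanned by elements of $A$, and put $M=C\cap(\xi+\Lambda)$. Each $v\in M$ lies in the interior of the cone over a unique $\tau(v)\in\Sigma_\omega$. Set $\psi(v)=\ell_{\tau(v)}(v)$. For any other $\tau\in\Sigma_\omega$ we have $\ell_\tau(v)<\psi(v)$, because $c_\tau$ is non-negative, and is positive on $\tau(v)\setminus\tau$.

Let $M_0$ be the set of those $v\in M$ whose coordinates in the basis $\tau(v)$ are all less than $1$. Each $\tau\in\Sigma_\omega$ contributes exactly $\vol\tau$ points to it, so $|M_0|=\vol A$.

Take $v\in M_0$ and $i\notin\tau(v)$, and let $\tau'=\tau(v+a_i)$. Separating the integer and fractional parts of the coordinates of $v+a_i$ in the basis $\tau'$, we get
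\begin{align}\label{eqn-move}
v+a_i=v'+Am,\qquad v'\in M_0,\quad m\in\NN^I\text{ supported on }\tau'.
\end{align}
Applying $\ell_{\tau'}$ gives
\begin{align}\label{eqn-move-height}
\psi(v')+\omega\cdot m=\ell_{\tau'}(v)+\ell_{\tau'}(a_i)<\psi(v)+\omega_i .
\end{align}
The inequality is strict in the first summand if $\tau'\neq\tau(v)$, and in the second if $\tau'=\tau(v)$.

Now take $z_i$ copies of each $i\in I$, and join $v\in M_0$ to all the copies of all $i\notin\tau(v)$. Let $M'\subseteq M_0$ be non-empty and let $\sigma=\bigcap_{v\in M'}\tau(v)$. Then $M'$ has exactly $z(I\setminus\sigma)$ neighbours, and by hypothesis
\begin{align*}
z(I\setminus\sigma)\ge\st(\sigma)\ge|M'| .
\end{align*}
By Hall's theorem we can choose an index $i(v)\notin\tau(v)$ for every $v\in M_0$, so that each $i$ is chosen at most $z_i$ times.

With $i=i(v)$, equation \eqref{eqn-move} defines a map $v\mapsto v'$ of the finite set $M_0$ to itself. Let $v_1,\dots,v_k$ be a cycle of this map, let $m_1,\dots,m_k$ be the corresponding vectors $m$, and put
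\begin{align*}
w=\sum_{j=1}^k\one_{\{i(v_j)\}}-\sum_{j=1}^km_j .
\end{align*}
Summing \eqref{eqn-move} and \eqref{eqn-move-height} around the cycle gives $Aw=0$ and $\omega\cdot w>0$. The $v_j$ are distinct, so $w^+\le z$ and $w$ has degree at most $k\le\vol A$.
\end{proof}

\begin{exmpl}
Suppose that $\Sigma_\omega$ consists of a single simplex $\tau$. Then the hypothesis says that $z(I\setminus\tau)\ge\vol\tau$. The proposition reduces to the fact that any $|G|$ elements of a finite abelian group $G$ have a non-empty subsum equal to zero, where $G$ is the quotient of $\Lambda$ by the lattice which $\tau$ generates. This is the pigeonhole argument in Gomory's group relaxation \cite{Gom69}.
\end{exmpl}

\begin{exmpl}\label{exmpl-hypersurface}
Consider the hypersurface $x_1\cdots x_m=y_1\cdots y_m$, for which $\vol A=m$. One of its two triangulations has $m$ simplices of volume $1$, each omitting one of the $x_j$. A face which omits exactly $k$ of the $x_j$ has $\st(\sigma)=k$. So there is no deficient face for the monomial $x_1\cdots x_m$, and the proposition recovers the equation.
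\end{exmpl}

\noindent\textbf{Remark.} When $A$ generates $\Lambda$, the set $M$ spans a conic divisorial ideal of the normalisation, in the sense of Bruns and Gubeladze \cite{BG03}. The proposition is a combinatorial counterpart of the formula of Kapranov, Sturmfels and Zelevinsky \cite{KSZ92} for the initial terms of the Chow form of $X_A$, in which each $\tau$ occurs with exponent $\vol\tau$.

\section{Volumes of Stars}\label{sec-stars}

In this section we derive bounds from the existence of a deficient face. They apply to any real relation $u$ with $u^+\le z$.

\subsection{Lifted Polytopes}

\begin{lemma}\label{lemma-pyramids}
Let $\omega\in\RR^I$, and let $\mathcal T$ be a set of bases with pairwise disjoint interiors, all of which satisfy $c_\tau\ge0$. Then for every $i\in I$
\begin{align*}
\sum_{\tau\in\mathcal T}c_\tau(i)\vol\tau\;\le\;\Bigl(\max_\tau\omega(\tau)-\min_\tau\omega(\tau)\Bigr)\vol A,
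\end{align*}
where the maximum and the minimum are taken over all bases.
\end{lemma}

\begin{proof}
Let $\hat P$ be the convex hull of the points $\hat a_j=(a_j,\omega_j)$. We measure its $(d+1)$-dimensional normalised volume with respect to $\Lambda\oplus\ZZ$.

Each $\tau\in\mathcal T$ lifts to a simplex in the lower boundary of $\hat P$. The pyramid over this simplex with apex $\hat a_i$ has volume $c_\tau(i)\vol\tau$. These pyramids lie in $\hat P$ and have disjoint interiors, so the left-hand side is at most the volume of $\hat P$.

Let $\Sigma$ and $\Sigma'$ be adapted to $\omega$ and $-\omega$. They lift to the lower and the upper boundary of $\hat P$. Integrating the height over each simplex, we find that the volume of $\hat P$ is
\begin{align*}
\sum_{\tau\in\Sigma'}\omega(\tau)\vol\tau-\sum_{\tau\in\Sigma}\omega(\tau)\vol\tau ,
\end{align*}
and this is at most the right-hand side.
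\end{proof}

\begin{prps}\label{prps-width}
Let $T\subseteq I$ and let $\omega$ be $\one_T$ or $-\one_T$. Let $\Sigma$ be adapted to $\omega$, and let $\sigma$ be a deficient face of $\Sigma$ for $z$. Then every relation $u$ with $u^+\le z$ satisfies:
\begin{enumerate}
\item $\omega\cdot u\le\rho(T)\vol A$.
\item If $\omega=\one_T$ and $T\subseteq\sigma$, then $u(T)\le\vol A$.
\end{enumerate}
\end{prps}

\begin{proof}
Let $\mathcal T$ be the set of $\tau\in\Sigma$ which contain $\sigma$. For such a $\tau$, the function $c_\tau$ is non-negative and vanishes on $\sigma$. As $Au=0$,
\begin{align*}
\omega\cdot u=\sum_iu_i\,c_\tau(i)\le\sum_{i\notin\sigma}z_i\,c_\tau(i).
\end{align*}
Multiply by $\vol\tau$ and sum over $\mathcal T$. Since $z(I\setminus\sigma)<\st(\sigma)$, we obtain
\begin{align}\label{eqn-average}
\omega\cdot u\le\max_{i\in I}\sum_{\tau\in\mathcal T}c_\tau(i)\vol\tau .
\end{align}
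The first part now follows from Lemma \ref{lemma-pyramids} and \eqref{eqn-basis-count}.

For the second part we may assume that $T$ is non-empty. It is independent, being contained in a face. Pass to $A/T$, and give $o$ height $1$ and all the other points height $0$. For $\tau\in\mathcal T$ the form $\ell_\tau$ vanishes on $W$, so it descends to $\ell_{\bar\tau}$. Hence $c_{\bar\tau}(i)=c_\tau(i)\ge0$ for $i\notin T$.

We claim that the simplices $\bar\tau$, for $\tau\in\mathcal T$, have disjoint interiors. Suppose that $v$ and $v'$ are interior points of the cones over $\tau$ and $\tau'$, and that they have the same image. Then $v-v'=At$ for some $t$ supported on $T$. The point $v+At^-=v'+At^+$ is interior to both cones, so $\tau=\tau'$.

In $A/T$ the total height of any basis is $0$ or $1$. So by \eqref{eqn-contract} and Lemma \ref{lemma-pyramids}, the right-hand side of \eqref{eqn-average} is at most $m_T\vol(A/T)$. This is at most $\vol A$ by Lemma \ref{lemma-monotone}.
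\end{proof}

\subsection{Mixed Volumes}

The second part of Proposition \ref{prps-width} does not involve the Gale rank, but it requires the deficient face to contain $T$. To arrange this, we show that the simplices which omit only a few points of $T$ have small total volume.

\begin{prps}\label{prps-levels}
Let $V\ge\max(2,\vol A)$. Let $T$ be a proper subset of $I$ with $\rho=\rho(T)>0$, and let $\Sigma$ be adapted to $\one_T$. Then for every integer $j\ge1$
\begin{align*}
\sum_{\tau\in\Sigma,\;|T\setminus\tau|<j}\vol\tau\;\le\;\frac{j}{\rho}\,V\log_2V .
\end{align*}
\end{prps}

\begin{proof}
This is trivial for $j>\rho$, so assume $j\le\rho$. Let $P=\conv A$ and $Q=\conv(a_i)_{i\notin T}$. For $k\ge0$ let $G_k$ be the total volume of those $\tau\in\Sigma$ for which $|\tau\cap T|\le k$. We first identify the $G_k$ with mixed volumes.

For $v\in P$ let $\psi(v)$ be the least value of $y(T)$ over all $y\ge0$ with $Ay=v$. Then for $0\le t\le 1$
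\begin{align*}
\{v\in P:\psi(v)\le t\}=tP+(1-t)Q .
\end{align*}
On a simplex $\tau\in\Sigma$ we have $\psi=\ell_\tau$, which is the sum of the barycentric coordinates indexed by $\tau\cap T$. Note that $|\tau\cap T|\le d$, since otherwise $\ell_\tau=\deg$ and $c_\tau$ would be negative outside $T$.

The sum of $r$ barycentric coordinates of a uniform point in a $d$-simplex is distributed as the $r$-th smallest of $d$ independent uniform points in $[0,1]$. So it is at most $t$ with probability $\sum_{k\ge r}\binom dkt^k(1-t)^{d-k}$, and this formula also holds for $r=0$. Summing over $\Sigma$, we get
\begin{align*}
\vol\bigl(tP+(1-t)Q\bigr)=\sum_{k=0}^d\binom dkt^k(1-t)^{d-k}\,G_k .
\end{align*}
Thus for $0\le k\le d$ the number $G_k$ is the normalised mixed volume of $k$ copies of $P$ and $d-k$ copies of $Q$. The Alexandrov--Fenchel inequality (\cite{Sch14}, Section 7.3) gives
\begin{align*}
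G_k^2\ge G_{k-1}G_{k+1}
\end{align*}
for $0<k<d$. The same holds for $k\ge d$, because there $G_k=\vol A$.

Put $F_j=G_{|T|-j}$, the volume of the simplices which omit at least $j$ points of $T$. Then $F_0=\vol A$. We claim that $F_\rho\ge1$. Take a general point of $Q$ and a simplex $\tau\in\Sigma$ containing it. As $\psi$ vanishes at this point, it lies in the convex hull of $\tau\setminus T$. So $\tau\setminus T$ has at least $\rk(a_i)_{i\notin T}$ elements. By \eqref{eqn-gale-rank}, $\tau$ omits at least $\rho$ points of $T$.

Hence $F_0,\dots,F_\rho$ is a log-concave sequence of positive integers, and so $F_j\ge F_0^{1-j/\rho}$. The sum to be estimated is
\begin{align*}
F_0-F_j\le F_0\bigl(1-F_0^{-j/\rho}\bigr)\le\frac j\rho\,F_0\ln F_0 ,
\end{align*}
and the result follows.
\end{proof}

\begin{cor}\label{cor-spread}
Let $V$, $T$ and $\Sigma$ be as in Proposition \ref{prps-levels}, and suppose that $\Sigma$ has a deficient face for $z$. If
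\begin{align*}
z_i\ge\frac{2V\log_2V}{\rho(T)}\quad\text{for all }i\in T,
\end{align*}
then $u(T)\le V$ for every relation $u$ with $u^+\le z$.
\end{cor}

\begin{proof}
Let $\sigma$ be deficient and let $k=|T\setminus\sigma|$. Every simplex containing $\sigma$ omits at most $k$ points of $T$. Therefore
\begin{align*}
\frac{2k}{\rho(T)}\,V\log_2V\le z(I\setminus\sigma)<\st(\sigma)\le\frac{k+1}{\rho(T)}\,V\log_2V .
\end{align*}
This forces $k=0$, and the second part of Proposition \ref{prps-width} applies.
\end{proof}

\begin{exmpl}\label{exmpl-segre}
Let $X_A$ be the Segre variety $\mathbb P^1\times\mathbb P^{m-1}$. Then $\conv A$ is a prism over a simplex, of volume $m$ and codimension $m-1$. Let $T$ be the top face, so that $\rho(T)=m-1$. Every triangulation is a staircase, whose simplices omit $0,1,\dots,m-1$ points of $T$. The sum in Proposition \ref{prps-levels} equals $j$ for $j\le m$. So here the estimate is sharp apart from the logarithm and the factor $m/(m-1)$.
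\end{exmpl}

\section{Counting Simplices}\label{sec-counting}

\subsection{The Total Volume of All Bases}

\begin{prps}\label{prps-total}
Let $A$ be a configuration of codimension $c$. Then
\begin{align*}
\sum_{\text{all bases }\tau}\vol\tau\;\le\;2^c\vol A .
\end{align*}
\end{prps}

The proof counts lattice points in half of the zonotope of the Gale dual. The same lattice points index components of coamoeba complements in the work of Forsg{\aa}rd and Johansson \cite{FJ15}, and modules of covariants in that of \v{S}penko and Van den Bergh \cite{SVdB17}. The matrix $H$ below is the matrix of Hilbert series of the spaces of maps between such modules.

We use two standard facts (\cite{BP99}, Sections 2 and 3). Firstly, linear relations between the indicator functions of polyhedral cones are preserved by passing to the dual cones. Secondly, the generating function of lattice points extends to a linear map from the span of the indicator functions of rational polyhedra to the rational functions, and this map vanishes on the polyhedra which contain a line.

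\begin{proof}
Both sides scale in the same way when the lattice is changed, so we may assume that $A$ generates $\Lambda$. We may also assume $c>0$. Write $A^*\mu=(\mu(a_i))_{i\in I}$ for $\mu\in\Lambda^*_\RR$, and let
\begin{align*}
\pi:\ZZ^I\to\ZZ^I/A^*\Lambda^*\simeq\ZZ^c
\end{align*}
be the quotient map. By Gale duality, the absolute values of the non-zero maximal minors of $\pi$ are the numbers $\vol\tau$. So the open zonotope $\pi\bigl((0,\frac12)^I\bigr)$ has Euclidean volume $2^{-c}\sum_\tau\vol\tau$.

By averaging, some translate of $\ZZ^c$ meets this zonotope in $m\ge2^{-c}\sum_\tau\vol\tau$ points. That is, there are vectors $e_1,\dots,e_m\in\ZZ^I$ with distinct images under $\pi$, a vector $\xi\in\RR^I$ and forms $\mu_\alpha\in\Lambda_\RR^*$ such that
\begin{align*}
\epsilon_\alpha=\xi+e_\alpha+A^*\mu_\alpha\in(0,\tfrac12)^I\qquad(\alpha=1,\dots,m).
\end{align*}
These conditions are open, so we can take the $\mu_\alpha$ rational. We have to show that $m\le\vol A$.

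Consider the $m\times m$ matrix of power series
\begin{align*}
H_{\alpha\beta}=\sum x^k,\qquad k\in\NN^I,\quad\pi(k)=\pi(e_\alpha-e_\beta).
\end{align*}
Its constant term is the identity matrix, so its determinant is non-zero.

The integer vectors $k$ with $\pi(k)=\pi(e_\alpha-e_\beta)$ are those of the form $k=e_\alpha-e_\beta+A^*\mu$ with $\mu\in\Lambda^*$. Put $\nu=\mu_\alpha-\mu_\beta-\frac12\deg$. Then
\begin{align*}
A^*(\mu-\nu)=k+\bigl(\epsilon_\beta-\epsilon_\alpha+\tfrac12\one_I\bigr),
\end{align*}
and all the entries of the vector in brackets lie in $(0,1)$. Hence for each $i$
\begin{align*}
k_i\ge0\iff(\mu-\nu)(a_i)\ge0 .
\end{align*}
So, up to a monomial factor, $H_{\alpha\beta}$ is the generating function of the lattice points in $\nu+C^\vee$, where $C$ is the cone spanned by $A$.

Choose a triangulation $\Sigma$. The indicator function of $C$ is the sum of those of the cones over the $\tau\in\Sigma$, modulo cones of lower dimension. The duals of the latter contain lines. By the two facts above, we have an identity of matrices of rational functions
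\begin{align*}
H=\sum_{\tau\in\Sigma}H^\tau .
\end{align*}
Here $H^\tau_{\alpha\beta}$ is the generating function of those $k\in\ZZ^I$ with $\pi(k)=\pi(e_\alpha-e_\beta)$ which are non-negative on $\tau$.

Suppose that $\pi(e_\alpha-e_{\alpha'})=\pi(f)$ for some integer vector $f$ supported outside $\tau$. Then row $\alpha$ of $H^\tau$ is $x^f$ times row $\alpha'$. The images of such vectors $f$ form a subgroup of index $\vol\tau$ in $\ZZ^c$, so $H^\tau$ has rank at most $\vol\tau$. Therefore $m=\rk H\le\vol A$.
\end{proof}

\begin{exmpl}
In Example \ref{exmpl-hypersurface} there are $2m$ bases, and in Example \ref{exmpl-segre} there are $2^{m-1}m$. All of them have volume $1$, so equality holds in both cases.
\end{exmpl}

\subsection{Two Logarithmic Bounds}

\begin{cor}\label{cor-dense}
Let $S$ be a proper subset of $I$. Then there is a subset $R\subseteq S$ such that
\begin{align*}
\rho(R)\le\log_2\vol A\qquad\text{and}\qquad\rho(T)\ge\tfrac14|T|\quad\text{for all }T\subseteq S\setminus R .
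\end{align*}
\end{cor}

\begin{proof}
Choose $R\subseteq S$ to maximise $|R|-4\rho(R)$. For $T\subseteq S\setminus R$ we get $|T|\le4(\rho(R\cup T)-\rho(R))\le4\rho(T)$, which is the second assertion.

Let $r=\rho(R)$. By maximality, any $R'\subseteq R$ of Gale rank $j$ omits at least $4(r-j)$ elements of $R$. We build a subset of $R$ of size $r$ and Gale rank $r$ one element at a time. After $j$ steps, take for $R'$ the set of elements which do not increase the rank. This shows that there are at least $4(r-j)$ choices for the next element. So there are at least $4^rr!$ ordered subsets of this kind, and at least $4^r$ unordered ones.

Let $E$ be a maximal linearly independent subset of $I\setminus R$. In $A/E$ all the points outside $R$ coincide with $o$. Let $B$ be the configuration made of $o$ and the images of the points of $R$. By \eqref{eqn-gale-rank} it has codimension $r$, and removing from it any one of our subsets leaves a basis. Proposition \ref{prps-total} and Lemma \ref{lemma-monotone} give $4^r\le2^r\vol B\le2^r\vol A$.
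\end{proof}

For the next bound we use Siegel's lemma in the form due to Bombieri and Vaaler \cite{BV83}. If an integer matrix $A$ of full row rank has kernel of dimension $c>0$, then there is a non-zero integer vector $w$ in that kernel with $\max|w_i|\le\det(AA^t)^{1/2c}$. Its use for bounding the supports of integer solutions is due to Aliev, De Loera, Oertel and O'Neill \cite{ADOO17}.

\begin{cor}\label{cor-sparse}
If $A$ has no non-zero relation with all entries in $\{0,\pm1\}$, then its codimension $c$ is at most $2\log_2\vol A$.
\end{cor}

\begin{proof}
We may assume $c>0$. Siegel's lemma, the Cauchy--Binet formula and Proposition \ref{prps-total} give
\begin{align*}
4^c\le\det(AA^t)=\sum_\tau(\vol\tau)^2\le\vol A\cdot\sum_\tau\vol\tau\le2^c(\vol A)^2 ,
\end{align*}
as required.
\end{proof}

\section{Minimal Generators}\label{sec-generators}

\subsection{Disconnected Fibres}\label{subsec-fibres}

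We return to the setting of the introduction, with $V\ge2$ and $\lambda=\log_2V$. Suppose that $I_A$ needs a generator of degree $D>V$.

The \emph{fibre} over $b\in\ZZ^{d+1}$ is the set of $p\in\NN^n$ with $Ap=b$. Call two of its elements adjacent if their supports meet. If $p$ and $q$ are adjacent, then $x^p-x^q$ is a multiple of a binomial of smaller degree in $I_A$. So some fibre of degree $D$ is disconnected. Take two of its components, and choose in each an element whose support is as small as possible. Let $S$ and $S'$ be the two supports. They are disjoint.

We now discard all the other points. From here on $I=S\sqcup S'$, and $A$ is the resulting configuration, in the lattice which it generates. The dimension has not increased, and $\vol A\le V$ by Lemma \ref{lemma-monotone}.

An element of the fibre whose support met both $S$ and $S'$ would connect the two components. So the fibre is now a disjoint union $\mathcal F\sqcup\mathcal F'$, where the elements of $\mathcal F$ are supported in $S$ and those of $\mathcal F'$ in $S'$. Every element of $\mathcal F$ is adjacent to the one we chose, so by minimality its support is the whole of $S$.

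\begin{lemma}\label{lemma-pure}
Let $p\in\mathcal F$, and let $w$ be an integral relation of degree at most $V$ with $w^+\le p$. Then $w$ is supported in $S$ and $p-w\in\mathcal F$. The same holds for $\mathcal F'$ and $S'$.
\end{lemma}

\begin{proof}
The vector $p-w$ lies in the fibre. It is at least $p-w^+$, which is non-zero because $D>V$. So its support meets $S$, and it belongs to $\mathcal F$.
\end{proof}

\begin{lemma}\label{lemma-s}
The space of relations supported in $S$ has dimension $s\le2\lambda$.
\end{lemma}

\begin{proof}
Suppose that $w$ is a non-zero relation supported in $S$ with entries in $\{0,\pm1\}$. Take $p\in\mathcal F$, and let $t$ be the least of the $p_i$ with $w_i=1$. Then $p-tw$ is an element of $\mathcal F$ whose support is smaller than $S$, which is impossible. Now apply Corollary \ref{cor-sparse} and Lemma \ref{lemma-monotone} to the subfamily indexed by $S$.
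\end{proof}

\subsection{Bounds on the Exponents}

Fix a subset $R\subseteq S$ as in Corollary \ref{cor-dense}, and a generic $\eta\in\RR^I$.

\begin{lemma}\label{lemma-single}
For every $p\in\mathcal F$ and $i\in S$ we have $p_i\le V$.
\end{lemma}

\begin{proof}
Let $\omega=-\one_{\{i\}}$, and take $\epsilon>0$ small enough for $\Sigma_{\omega+\epsilon\eta}$ to be adapted to $\omega$. Let $q$ minimise $(\omega+\epsilon\eta)\cdot q$ over $\mathcal F'$.

If this triangulation had no deficient face for $q$, then Proposition \ref{prps-reduction} and Lemma \ref{lemma-pure} would give an element $q-w$ of $\mathcal F'$ with a smaller value. So there is a deficient face. Applying the first part of Proposition \ref{prps-width} to $u=q-p$, we get $p_i=\omega\cdot u\le\rho(\{i\})V\le V$.
\end{proof}

\begin{lemma}\label{lemma-R}
There is $p\in\mathcal F$ with $p(R)\le\lambda V$.
\end{lemma}

\begin{proof}
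Let $\omega=\one_R$, and let $p$ minimise $(\omega+\epsilon\eta)\cdot p$ over $\mathcal F$, with $\epsilon$ small. As in the previous proof, there is a deficient face for $p$. Take any $q\in\mathcal F'$ and apply the first part of Proposition \ref{prps-width} to $u=p-q$. This gives $p(R)\le\rho(R)V\le\lambda V$.
\end{proof}

It remains to treat $S\setminus R$. The relevant sets $T$ now depend on $p$, so we can no longer choose $p$ to suit the triangulation. Instead we split $p$ into real vectors with independent supports.

\begin{lemma}\label{lemma-T}
Let $p\in\mathcal F$, and let $T\subseteq S\setminus R$ have more than $8s$ elements. If
\begin{align*}
p_i\ge\frac{16\lambda V}{|T|}\quad\text{for all }i\in T,
\end{align*}
then $p(T)\le(s+1)V$.
\end{lemma}

\begin{proof}
The polytope $\{y\in\RR^S:y\ge0,\;Ay=Ap\}$ has dimension at most $s$, and its vertices have linearly independent supports. By Carath\'eodory's theorem
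\begin{align*}
p=\sum_{k=0}^st_ky_k,\qquad t_k\ge0,\quad\sum t_k=1,
\end{align*}
for some vertices $y_k$. It is enough to show that $t_ky_k(T)\le V$ for each $k$.

Extend the support of $y_k$ to a maximal independent subset $S_k$ of $S$, so that $|S\setminus S_k|=s$. The points indexed by $S_k\cup S'$ form a configuration $A_k$ in the same lattice as $A$, with $\vol A_k\le V$. Let $z$ be the restriction of $p$ to $S_k\cup S'$, and let $T_k=T\cap S_k$.

The relations of $A_k$ form a subspace of codimension $s$ in the space of relations of $A$. So the Gale rank of $T_k$ in $A_k$ is at least
\begin{align*}
\rho(T)-s\ge\tfrac14|T|-s>\tfrac18|T| .
\end{align*}

Let $\Sigma$ be a triangulation of $A_k$ adapted to $\one_{T_k}$. It has a deficient face for $z$. Indeed, otherwise Proposition \ref{prps-reduction} and Lemma \ref{lemma-pure} would give a non-zero relation supported in the independent set $S_k$.

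All the hypotheses of Corollary \ref{cor-spread} now hold for $A_k$, $T_k$ and $z$. Take $q\in\mathcal F'$. Then $u=t_k(y_k-q)$ is a relation of $A_k$ with $u^+=t_ky_k\le z$. Hence $t_ky_k(T)=u(T_k)\le V$.
\end{proof}

\subsection{Summary}

We can now add up the three estimates.

\begin{theorem}[Degree Bound]\label{thm-main}
Let $X_A$ be a projective toric variety of dimension $d$ and degree $V\ge2$ over any field, and put $\lambda=\log_2V$. Then $I_A$ is generated by binomials of degree at most
\begin{align*}
V\lambda\cdot\min\bigl\{\,100\,\lambda,\;\;33+16\ln(d+1+2\lambda)\,\bigr\}.
\end{align*}
\end{theorem}

\begin{proof}
Let $D$ be the degree of a minimal generator. We may assume that $D>V$, so that we are in the situation of Section \ref{subsec-fibres}. Take $p$ as in Lemma \ref{lemma-R}. Then $D=p(S)$ and $p(R)\le\lambda V$.

List the entries of $p$ on $S\setminus R$ as
\begin{align*}
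p_{(1)}\ge p_{(2)}\ge\dots\ge p_{(h)}\ge1 .
\end{align*}
Let $j_0$ be the largest $j\in\{0,\dots,h\}$ for which either $j\le8s$ or $j\,p_{(j)}\ge16\lambda V$. If $j_0\le8s$, then the first $j_0$ entries add up to at most $8sV$, by Lemma \ref{lemma-single}. Otherwise they add up to at most $(s+1)V$, by Lemma \ref{lemma-T}. By Lemma \ref{lemma-s}, their sum is at most $16\lambda V$ in both cases.

If $j_0=h$, then $D\le17\lambda V$ and we are done. If not, then $p_{(j)}<16\lambda V/j$ for all $j>j_0$, and so
\begin{align}\label{eqn-final}
D\le17\lambda V+16\lambda V\sum_{j=1}^h\frac1j\le\lambda V\,(33+16\ln h).
\end{align}

We have $h\le|S|\le d+1+s\le d+1+2\lambda$, which gives the second of the two bounds. We also have $h\le h\,p_{(h)}<16\lambda V$. Since $\lambda\ge1$ and $\ln\lambda\le\lambda/e$, this gives
\begin{align*}
\ln h\le\ln16+\lambda\ln2+\ln\lambda\le4\lambda .
\end{align*}
Substituting in \eqref{eqn-final}, we obtain $D\le97\lambda^2V$, which gives the first.
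\end{proof}

\end{document}
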